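\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2cm]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\DD}{\mathcal{D}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{\Large\bf The Onsager exponent for ideal MHD with nonzero magnetic helicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $\beta<1/3$ we construct $C^\beta$ weak solutions of the three-dimensional ideal MHD equations which conserve neither the total energy nor the cross helicity, while the magnetic field has no zeros and has nonzero magnetic helicity. No symmetry is imposed. The best exponent previously known in this setting was $1/5$. Such solutions also exist in $L^p_tC^\alpha_x$ for every $\alpha<\max\{1/3,1/p\}$, and this threshold is sharp. The proof is a convex integration scheme with temporal intermittency, as in \cite{CL21,WZ23}, in which the induction equation holds exactly at every step.

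\noindent{\bf MR Subject Classification:} 35Q35; 76W05; 35D30; 35A02.
\end{abstract}

\section{Introduction}

We study the conservation laws of the ideal magnetohydrodynamic (MHD) equations on $\T^3=\mathbb R^3/\mathbb Z^3$,
\begin{equation}\label{MHD}
\left\{\begin{aligned}
&\partial_tv+\Div(v\otimes v-B\otimes B)+\nabla\pi=0,\\
&\partial_tB=\curl(v\times B),\qquad \Div v=\Div B=0.
\end{aligned}\right.
\end{equation}
Here $v$ is the velocity and $B$ is the magnetic field. By a weak solution we mean a continuous pair $(v,B)$ on $[0,T]\times\T^3$ which satisfies \eqref{MHD} in distributions for some $\pi$. Smooth solutions conserve the total energy, the cross helicity and, when $B$ has zero mean, the magnetic helicity:
\[
\mathcal E=\frac12\int_{\T^3}(|v|^2+|B|^2),\qquad \mathcal H_c=\int_{\T^3}v\cdot B,\qquad \mathcal H_m=\int_{\T^3}\curl^{-1}B\cdot B .
\]

\subsection{Background}

For the Euler equations, that is for $B=0$, the H\"older threshold for energy conservation is $1/3$. Conservation above it is due to Constantin, E and Titi \cite{CET94}. Counterexamples below it are due to Isett \cite{Ise18} and, in the plane, to Giri and Radu \cite{GR24}. They rest on the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS13}.

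For \eqref{MHD}, regularity above $1/3$ forces the conservation of $\mathcal E$ and $\mathcal H_c$ \cite{CKS97,KL07}. The magnetic helicity is much more robust: every solution in $L^3_{t,x}$ conserves it \cite{KL07}. One therefore expects, all the way up to the exponent $1/3$, solutions whose energy and cross helicity change while a nonzero magnetic helicity persists. See \cite{BV21} for the Onsager-type conjectures for MHD and their relation to Taylor's theory of relaxation. The main constructions of non-conservative solutions are the following.
\begin{enumerate}[(I).]
\item \cite{BBV20} (Beekie, Buckmaster and Vicol): unbounded solutions of finite energy, with $\mathcal H_m$ not conserved.
\item \cite{FLS21,FLS24} (Faraco, Lindberg and Sz\'ekelyhidi): bounded solutions, first with $\mathcal H_m=0$ and then with $\mathcal H_m\ne0$.
\item \cite{MNY25} (Miao, Nie and Ye): $C^\beta$ solutions for $\beta<1/3$, by a symmetry reduction to a $2\frac12$-dimensional Euler flow.
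\item \cite{EPP25} (Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas): $C^\beta$ solutions for a small $\beta>0$, without symmetry and with $\mathcal H_m\neq0$.
\item \cite{GS26} (Giardi and Sz\'ekelyhidi): $C^\beta$ solutions for $\beta<1/5$, in the setting of (IV).
\end{enumerate}
Comments:

In (III) the magnetic field is passive and carries no magnetic helicity. In the setting of (IV) and (V), the range $1/5\le\beta<1/3$ has to our knowledge remained open.

Our approach comes from the linear transport equation. There Cheskidov and Luo \cite{CL21} and Wu and Zhang \cite{WZ23} gain spatial regularity by concentrating the perturbation in time. A temporal corrector accounts for the difference between the concentrated term and its time average. For the Euler equations the same idea gives non-conservative solutions in $L^{3/2-}_tC^{1/3}_x\cap L^1_tC^{1-}_x$, with unbounded energy \cite{CL22}. Solutions which are smooth outside a small set of times are constructed in \cite{BCV22,CL22,DH22}.

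\subsection{Main results}

We call $f$ \emph{Gevrey} if $\|\nabla^kf\|_{L^\infty}\le C^{k+1}k!^2$ for all $k$, uniformly in time. Real analytic fields are Gevrey. Our main result closes the gap between $1/5$ and $1/3$.

\begin{theorem}\label{thm1}
Let $T>0$, $1\le p\le\infty$ and $0<\alpha<\max\{1/3,1/p\}$. Let $B_*$ be a Gevrey divergence-free field on $\T^3$, with zero mean and without zeros. Then \eqref{MHD} has a H\"older continuous weak solution $(v,B)\in L^p(0,T;C^\alpha(\T^3))$ such that $B$ has no zeros, $B(0)=B(T)=B_*$, and
\[
\mathcal E(T)=\tfrac12\mathcal E(0),\qquad \mathcal H_c(T)=0\neq\mathcal H_c(0),\qquad \mathcal H_m(t)=\mathcal H_m(0)\ \text{ for all }t .
\]
If $\alpha<1/3$, the solution can be taken in $C^\alpha([0,T]\times\T^3)$.
\end{theorem}

\begin{remark}
The field $B_*=(\sin2\pi x_3,\cos2\pi x_3,0)$ has $|B_*|=1$ and $\mathcal H_m=1/(2\pi)$. Its small perturbations give examples with $\mathcal H_m\neq0$ and no symmetry.
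\end{remark}

\begin{remark}
We do not claim that the energy is monotone in time. The borderline exponent is not treated, and neither are fields with zeros or fields which are only $C^\infty$.
\end{remark}

The range in Theorem~\ref{thm1} is sharp for every $p$.

\begin{corollary}\label{cor}
Let $1\le p\le\infty$ and $0<\alpha\le1$.
\begin{enumerate}[(i).]
\item If $\alpha<\max\{1/3,1/p\}$, some weak solution in $L^p_tC^\alpha_x$ with $\mathcal H_m\ne0$ conserves neither $\mathcal E$ nor $\mathcal H_c$.
\item If $\alpha>\max\{1/3,1/p\}$, every weak solution in $L^p_tC^\alpha_x$ conserves both.
\end{enumerate}
\end{corollary}

We deduce Theorem~\ref{thm1} from an approximation theorem, in which the given pair only has to solve the induction equation.

\begin{theorem}\label{thm2}
Let $0<\beta<1/3$ and $\epsilon>0$. Let $(v_0,B_0)$ be a smooth solution of the second line of \eqref{MHD} on $[0,T]\times\T^3$. Suppose that $v_0,\partial_tv_0,B_0$ are Gevrey, that $\int v_0\,dx$ is constant, and that $B_0$ has no zeros. Then \eqref{MHD} has a weak solution $(v,B)\in C^\beta([0,T]\times\T^3)$ with the following properties.
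\begin{enumerate}[(i).]
\item $(v,B)=(v_0,B_0)$ at $t=0$ and at $t=T$.
\item $\|B-B_0\|_{L^\infty_{t,x}}+\|v-v_0\|_{L^\infty_tH^{-1}_x}\le\epsilon$.
\item $(v,B)\in L^p_tC^\alpha_x$ whenever $1\le p<\infty$ and $0<\alpha\le\beta+\frac{1-3\beta}p-\epsilon$.
\item $(v,B)$ is smooth outside a closed set of times of Hausdorff dimension at most $\frac{2\beta}{1-\beta}+\epsilon$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Proof of Theorem~\ref{thm1}.} Apply Theorem~\ref{thm2} to $B_0=B_*$ and $v_0=(1-t/T)B_*$, with $\epsilon<\min|B_*|$. If $\alpha<1/3$, take $\beta=\alpha$. Otherwise $\alpha<1/p$, and (iii) applies when $\beta$ and $\epsilon$ are small. The values of $\mathcal E$ and $\mathcal H_c$ are given by (i). Since the solution is bounded, $\mathcal H_m$ is constant by \cite{KL07}. \qed

\medskip
\noindent\textbf{Proof of Corollary~\ref{cor}.} Part (i) follows from Theorem~\ref{thm1}. Part (ii) is the argument of \cite{CET94,CKS97}. The fields $z^\pm=v\pm B$ are bounded, so by interpolation they lie in $L^3_tC^{\alpha'}_x$ with $\alpha'=\alpha\min\{1,p/3\}>1/3$. They solve $\partial_tz^\pm+\Div(z^\pm\otimes z^\mp)+\nabla\pi=0$. After mollifying at scale $\ell$,
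\[
\Big|\frac d{dt}\frac12\|z^\pm_\ell\|_{L^2}^2\Big|=\Big|\int\big((z^\pm\otimes z^\mp)_\ell-z_\ell^\pm\otimes z_\ell^\mp\big):\nabla z^\pm_\ell\Big|\lesssim\ell^{3\alpha'-1}\|(v,B)\|_{C^{\alpha'}}^3 .
\]
Letting $\ell\to0$ shows that $\frac12\|z^\pm\|_{L^2}^2=\mathcal E\pm\mathcal H_c$ is constant. \qed

\subsection{Notations}

We write $(\nabla v)_{ij}=\partial_jv_i$ and $(\Div R)_i=\partial_jR_{ij}$. A vector field $Y$ is identified with the operator $Y\cdot\nabla$, so that $[Y,Z]=Y\cdot\nabla Z-Z\cdot\nabla Y$. For divergence-free fields, $[Y,Z]=-\curl(Y\times Z)$. The projection onto divergence-free fields of zero mean is $\PP$.

Let $\X$ be a finite family of vector fields on an open set. A \emph{word} of length $k$ is a product $W=X_1\cdots X_k$ with $X_i\in\X$. For $0<r\le1$ we set
\[
|f|_{\X,r}=\sum_{k\ge0}\frac{r^k}{k!^2}\max_{|W|=k}\|Wf\|_{L^\infty}.
\]
This norm is always taken at a fixed time.

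\section{Main Proposition and the Proof of Theorem~\ref{thm2}}

As in \cite{EPP25,GS26}, only the momentum equation is relaxed. A \emph{frozen pair} on a compact interval $I$ is a pair $(v,B)$ which is continuous on $I\times\T^3$, is smooth on each closed piece of a finite partition of $I$, and satisfies
\[
\partial_tB+[v,B]=0,\qquad\Div v=\Div B=0,\qquad\int v\,dx=0 .
\]
Its \emph{defect} is
\[
F(v,B)=\PP(\partial_tv+v\cdot\nabla v-B\cdot\nabla B).
\]
Statements about the defect ignore the finitely many partition times.

Fix $0<\eta\le1/100$. For $\lambda,G\ge1$ put
\[
\X(B;\lambda,G)=\{\lambda^{-1}\partial_1,\ \lambda^{-1}\partial_2,\ \lambda^{-1}\partial_3,\ \lambda^{-2\eta}G^{-1}B\cdot\nabla\}.
\]
A frozen pair has \emph{size} $(\lambda,G,\delta)$ on $I$ if at each time, with $\X=\X(B;\lambda,G)$,
\[
|\nabla v|_{\X,1},\ |\nabla B|_{\X,1}\le G,\qquad F(v,B)=\PP(\Div R+f),\qquad|R|_{\X,1},\ |f|_{\X,1}\le\delta
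\]
for some matrix field $R$ and vector field $f$. This property survives when $\lambda$, $G$ or $\delta$ is increased. A derivative along $B$ costs roughly $G$, which will be much less than $\lambda$. This is the critical balance of Goldreich and Sridhar \cite{GS95}.

\begin{proposition}\label{main}
Let $N\ge7$ and $c_0\ge1$. The following holds for all $\lambda\ge\lambda_*(\eta,N,c_0)$. Put $\kappa=\lambda^{-2\eta}$, and let the positive numbers $G,a,\tau,\mu,\Lambda,G',\tau',\tau''$ satisfy
\begin{equation}\label{par}
\begin{gathered}
\lambda^{1/2}\le G\le\kappa\lambda,\qquad\lambda^{-1}\le a\le\lambda,\qquad\tau G\le\kappa^2,\qquad\tau a\lambda\le\kappa,\\
\lambda/\kappa\le\mu\le\lambda^{-\eta}\Lambda,\qquad\lambda^\eta\max\{G,a\mu\}\le G'\le\Lambda\le\lambda^N,\\
\Lambda^{-1}\le\tau'\le\kappa\tau,\qquad\Lambda^{-N}\le\tau''\le\Lambda^{-7}.
\end{gathered}
\end{equation}
Let $(v,B)$ be a frozen pair of size $(\lambda,G,\lambda^{-\eta}a^2)$ on an interval $I$ of length $\tau$, with $c_0^{-1}\le|B|\le c_0$. Then there is a frozen pair $(v^1,B^1)$ on $I$, equal to $(v,B)$ at both endpoints, such that at all times
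\begin{align}
\|(v^1-v,B^1-B)\|_{L^\infty}+\Lambda^{-1}\|\nabla(v^1-v,B^1-B)\|_{L^\infty}&\le\lambda^\eta a,\label{inc1}\\
\|B^1-B\|_{L^\infty}+\|v^1-v\|_{H^{-1}}&\le\lambda^{-3\eta/2}a.\label{inc2}
\end{align}
Its defect vanishes outside the following subintervals of $I$, which have disjoint interiors:
\begin{enumerate}[(i).]
\item $432$ intervals of length $\tau'$, on which $(v^1,B^1)$ has size $(\Lambda,G',\lambda^\eta a/(\mu\tau'))$;
\item at most $\Lambda^6$ intervals of length $\tau''$, on which it has size $(\Lambda^3,\Lambda^3,\Lambda^{-N})$.
\end{enumerate}
\end{proposition}

\noindent\textbf{Proof of Theorem~\ref{thm2}.} By a Galilean transformation we may assume $\int v_0\,dx=0$. Choose $c_0$ with $2/c_0\le|B_0|\le c_0/2$.

\emph{Parameters.} Put $\bar\beta=\beta+\gamma$, $\eta=\gamma^2$ and $\nu=2\bar\beta+10\gamma$, where $\gamma>0$ is so small that
\begin{equation}\label{gam}
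11\gamma\le1-3\bar\beta,\qquad15\gamma\le\epsilon,\qquad\frac\nu{1-\bar\beta}\le\frac{2\beta}{1-\beta}+\epsilon .
\end{equation}
Fix $m\in\mathbb N$ such that $N:=(1+\gamma)^m\ge4/\gamma$. For a large $\lambda_1$ and $q\ge1$ define
\[
\lambda_{q+1}=\lambda_q^{1+\gamma},\quad G_q=\lambda_q^{1-\bar\beta},\quad a_q=\lambda_{q+1}^{-\bar\beta},\quad\tau_q=\lambda_q^{-4\eta}G_q^{-1},\quad K_q=\lceil\lambda_q^{2\bar\beta\gamma+8\eta}\rceil .
\]
The first step has to remove a defect of order one, and for it we set
\[
\lambda_0=\lambda_1^\gamma,\quad G_0=\lambda_0^{1/2},\quad a_0=\lambda_0^\eta,\quad\tau_0=T/\lceil\lambda_0^2\rceil,\quad K_0=\lceil\lambda_0^{-3}/\tau_1\rceil .
\]
For $q\ge0$ let $\delta_q=\lambda_q^{-\eta}a_q^2$ and $\mu_q=\lambda_q^{-\eta}G_{q+1}/a_q$. Step $q$ uses Proposition~\ref{main} with
\[
(\lambda,G,a,\tau,\mu)=(\lambda_q,G_q,a_q,\tau_q,\mu_q),\qquad(\Lambda,G',\tau',\tau'')=(\lambda_{q+1},G_{q+1},K_q\tau_{q+1},\tau_{q+1+m}).
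\]
For $q\ge1$, the first condition in \eqref{gam} gives
\[
\frac{\tau'}{\tau}\le2\lambda_q^{-(1-3\bar\beta)\gamma+8\eta}\le2\lambda_q^{-3\eta}\le\kappa,\qquad
\frac{\lambda_q^\eta a_q}{\mu_q\tau_{q+1}\delta_{q+1}}=\lambda_q^{2\eta}\lambda_{q+1}^{2\bar\beta\gamma+5\eta}\le K_q .
\]
This is where $\beta<1/3$ is needed. For $q=0$ we have $\lambda_0^{-3}\le\tau'\le2\lambda_0^{-3}$ and $\lambda_0^\eta a_0/(\mu_0\tau')\le\lambda_1^{4\gamma+\bar\beta-1}\le\delta_1$. The other inequalities in \eqref{par} are immediate.

Say that an interval has \emph{level} $q$ if it has length $\tau_q$ and the current pair has size $(\lambda_q,G_q,\delta_q)$ on it. By the above, each interval of type (i) produced in step $q$ splits into $K_q$ intervals of level $q+1$. Each interval of type (ii) has level $q+1+m$, because $\lambda_{q+1+m}=\Lambda^N$, $G_{q+1+m}\ge\Lambda^3$ and $\delta_{q+1+m}\ge\Lambda^{-N}$.

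\emph{Iteration.} By the proof of Lemma~\ref{calc}(ii) below, a word of length $k$ in $\partial_i$ and $B_0\cdot\nabla$, applied to a Gevrey function, is bounded by $C^{k+1}k!^2$. So for large $\lambda_1$ the interval $[0,T]$ splits into intervals of level $0$ for $(v_0,B_0)$.

Before step $q$ we have a frozen pair $(v_q,B_q)$ and a finite list of intervals with disjoint interiors. Each has been assigned a level $\ge q$, and their union $\mathcal B_q$ contains the time support of the defect. We apply Proposition~\ref{main} on each listed interval of level $q$, and replace that interval by the new ones. This defines $(v_{q+1},B_{q+1})$ and $\mathcal B_{q+1}\subset\mathcal B_q$. The sum over $q$ of the bounds \eqref{inc2} is at most $\sum_q\lambda_q^{-\eta/2}$, which tends to $0$ as $\lambda_1\to\infty$. Hence $c_0^{-1}\le|B_q|\le c_0$ at every step, and (ii) will hold.

Let $n_q$ be the total number of intervals assigned the level $q$. Then
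\[
n_{q+1}\le432K_qn_q+\lambda_{q+1-m}^6n_{q-m},
\]
where the last term is absent for $q<m$. For $q\ge1$ we have $432K_q\lambda_q^\nu\le\frac12\lambda_{q+1}^\nu$. For $q\ge m$ we have $\lambda_{q+1-m}^6\lambda_{q-m}^\nu\le\lambda_{q+1}^{7/N}\le\frac12\lambda_{q+1}^\nu$. By induction, $n_q\lesssim\lambda_q^\nu$.

\emph{The limit.} Let $d_q=(v_{q+1}-v_q,B_{q+1}-B_q)$. For $q\ge1$ and $0<\alpha\le1$, \eqref{inc1} gives $\|d_q\|_{L^\infty_tC^\alpha_x}\lesssim\lambda_{q+1}^{\alpha-\bar\beta+\eta}$. Thus $(v_q,B_q)$ converges in $C_tC^\beta_x$. Since $\delta_q\to0$, the limit $(v,B)$ is a weak solution, and it satisfies (i) and (ii).

By the equations and the boundedness of $\PP$ on $C^\beta$, the spatial mollification of $(v,B)$ at scale $\ell$ has time derivative $\lesssim\ell^{\beta-1}$. It differs from $(v,B)$ by $\lesssim\ell^\beta$. Taking $\ell$ equal to the time increment gives $(v,B)\in C^\beta([0,T]\times\T^3)$.

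The increment $d_q$ is supported on a set of times of measure at most $n_q\tau_q$. Therefore
\[
\|d_q\|_{L^p_tC^\alpha_x}\lesssim\lambda_q^{(\nu+\bar\beta-1)/p}\lambda_{q+1}^{\alpha-\bar\beta+\eta}\le\lambda_q^{\alpha-\beta-(1-3\beta)/p+14\gamma},
\]
which proves (iii). Outside $\mathcal B_q$ the pair $(v_q,B_q)$ is a smooth solution and is never changed again. The closed set $\bigcap_q\mathcal B_q$ is covered, for every $q$, by the intervals of levels $\ge q$. Since $\sum_qn_q\tau_q^s<\infty$ for $s>\nu/(1-\bar\beta)$, we obtain (iv). \qed

\section{Technical tools}

From now on the hypotheses of Proposition~\ref{main} are in force, and $\lambda$ is large. Constants depend only on $\eta,N,c_0$. We write $I=[t_0,t_1]$, $D=\partial_t+v\cdot\nabla$ and $\Gamma=G/\kappa$. By \eqref{par},
\begin{equation}\label{small}
\Gamma\le\lambda,\qquad\max\{\Gamma,a\lambda\}\le\kappa/\tau,\qquad\lambda/\mu\le\kappa .
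\end{equation}

\subsection{Gevrey estimates along the magnetic field}

Functions may also depend smoothly on a fast variable $\theta\in\T$ and on at most two parameters $\sigma\in[0,1]$. The pair $(v,B)$ depends on neither. Let $\X$ consist of $\X(B;\lambda,G)$, of $\partial_\theta$ and of the $\partial_\sigma$, and abbreviate $|f|_r=|f|_{\X,r}$. For $A=A(t)>0$ we write
\[
f\prec A\quad\text{or}\quad f=O(A)\qquad\text{if }\ |f(t)|_r\le A(t)/r\ \text{ for all $t$, with }r=(\log\lambda)^{-C}.
\]
The constant $C$ may grow from line to line. This is harmless, because the construction consists of a bounded number of operations. A vector field has \emph{cost} $A$ if it equals $\sum_{X\in\X}c_XX$ with $c_X\prec A$.

The next lemma holds for any finite family $\X$. Parts (i)--(iii) hold on any open set, and (iv) holds on any open set which moves with the flow of $\mathsf D$.

\begin{lemma}\label{calc}
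\begin{enumerate}[(i).]
\item If $f\prec A$ and $f'\prec A'$, then $ff'\prec AA'$, and $Xf\prec A$ for $X\in\X$.
\item Let $Y_1,Y_2,\dots$ be taken from a fixed finite set of operators, each the sum of a vector field of cost $1$ and a matrix $\prec1$. If $f\prec A$, then $\|Y_1\cdots Y_kf\|_{L^\infty}\le A(\log\lambda)^{C(k+1)}k!^2$ for all $k$.
\item If $\Psi$ is Gevrey near the range of $f$, and $Xf\prec1$ for all $X\in\X$, then $\Psi(f)\prec1$.
\item Let $\mathsf D$ be $\partial_s$ plus a vector field, with $s$ in an interval of length $S$. Suppose that $[\mathsf D,X]$ has cost $\kappa/S$ for all $X\in\X$. If $\mathsf Df=Mf+h$ with $M\prec\kappa/S$ and $h\prec A'(s)$, and if $f\prec A$ for one value of $s$, then $f\prec A+\int A'\,ds$.
\end{enumerate}
\end{lemma}
\begin{proof}
Leibniz' rule and the bound $(k+1)^2x^k\le4(1-x)^{-2}$ for $0<x<1$ give
\[
|ff'|_r\le|f|_r|f'|_r,\qquad|Xf|_{r'}\le4r(r-r')^{-2}|f|_r\quad(r'<r).
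\]
This proves (i). For (ii), use these inequalities $k$ times, lowering the radius by $r/(2k)$ each time, and note that $k^{2k}\le e^{2k}k!^2$. For (iii), add variables $y$ and the fields $\partial_{y_i}$, apply (ii) to $\Psi(y)$ and the operators $X+Xf\cdot\nabla_y$, and set $y=f$.

For (iv), commute $\mathsf D$ through a word of length $k$. There are $\binom k{j+1}$ terms in which $j$ derivatives fall on the coefficients of a commutator and $k-j$ fall on $f$. Moreover $\binom k{j+1}\binom kj^{-2}\le k-j$. So every partial sum $y(s,r)$ of the series $|f(s)|_r$ satisfies
\[
|\partial_sy|\le c\,(r\partial_ry+y)+|h|_{r_0}\qquad\text{for }r\le r_0=(\log\lambda)^{-C},
\]
where $c\lesssim\kappa/(Sr_0)$, so that $cS\le1$. Apply Gronwall's inequality along $r=r_0e^{-c|s-s_0|}$, where $s_0$ is the given value of $s$.
\end{proof}

Commutators of elements of $\X$ have cost $\kappa$. The induction equation says that $[D,B\cdot\nabla]=0$, so every $[D,X]$ has cost $G$. Hence (iv) applies on $I$ to $D+Y$ whenever $Y$ has cost $\kappa/\tau$. At a fixed time, it applies to $\partial_s+Y$ on $[0,1]$ whenever $Y$ has cost $\kappa$.

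The partial sums of the norms satisfy $|f|_r\le\|f\|_{L^\infty}+r\sum_X|Xf|_r$ and $|XB|_1\lesssim\kappa(1+|B|_1)$. It follows that
\begin{equation}\label{B1}
B\prec1,\qquad XB\prec\kappa\quad(X\in\X).
\end{equation}

The next lemma turns a small gain into an arbitrarily large one. Finite iterations of this kind go back to K\"all\'en \cite{Kal78}.

\begin{lemma}\label{iter}
Let $0<\varepsilon\le1$, and let $L\ge1$ be a fixed integer. Let $\mathcal N$ act on a linear space of fields, and suppose that $f\prec A$ implies $\mathcal N(f)\prec\varepsilon A$, also for families $f$ depending on an additional parameter. Then for each $f_0\prec A$ in the space there is $f$ in the space with
\[
f_0+f\prec\varepsilon A,\qquad f_0+f+\mathcal N(f)\prec\varepsilon^LA .
\]
\end{lemma}
\begin{proof}
Put $f^0=0$ and $f^{i+1}=-f_0-\mathcal N(f^i)$. Suppose that $f^{i+1}-f^i\prec\varepsilon^iA$, which is true for $i=0$. The family $f_\sigma=f^i+\sigma\varepsilon^{-i}(f^{i+1}-f^i)$, $\sigma\in[0,1]$, is $\prec A$. Hence $\partial_\sigma\mathcal N(f_\sigma)\prec\varepsilon A$. Integration over $[0,\varepsilon^i]$ gives $f^{i+2}-f^{i+1}\prec\varepsilon^{i+1}A$. Take $f=f^L$.
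\end{proof}

We fix $L=\lceil N(3N+11)/\eta\rceil$ and $\delta_*=\Lambda^{-3N-6}$. Then $\lambda^{-\eta L}\Lambda^4\le\Lambda^{-1}\delta_*$. A quantity $\prec\Lambda^{-1}\delta_*$ is called \emph{negligible}.

\subsection{Anti-divergence operators}

For a vector field $f$ and a matrix field $S$ let
\[
\mathcal Rf=\Delta^{-1}\big(\nabla\PP f+(\nabla\PP f)^T\big),\qquad\mathcal TS=-\Delta^{-1}\curl\Div S .
\]
Then $\mathcal Rf$ is symmetric, $\Div\mathcal Rf=\PP f$ and $\curl\mathcal TS=\PP\Div S$. As in Chemin's theory of striated regularity \cite{Che93}, singular integrals preserve regularity along $B$.

\begin{lemma}\label{CZ}
Let $\mathsf T$ be $\mathcal R$, $\mathcal R\Div$ or $\mathcal T$. If $f\prec A$, then $\mathsf Tf\prec A$ and $[D,\mathsf T]f\prec GA$.
\end{lemma}
\begin{proof}
These operators are sums of products of $\partial_i\Delta^{-1}$ and $\partial_i\partial_j\Delta^{-1}$, so it suffices to treat the latter. Both annihilate constants, and so
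\[
\mathsf Tf(x)=\int_{\T^3}\mathcal K(x-y)\big(f(y)-f(x)\big)\,dy .
\]
The kernel is harmonic away from $0$, and $|\nabla^k\mathcal K(z)|\le C^{k+1}k!\,|z|^{-3-k}$. The spatial fields in $\X$ have volume-preserving flows. They therefore act under the integral as the doubled fields $X_x+X_y$.

We estimate with respect to the doubled fields on a dyadic region $|x-y|\sim d$. We have $\nabla(Xf)=(X+c_X)\nabla f$, where $c_X$ is $0$ or $\Gamma^{-1}(\nabla B)^T$. By Lemma~\ref{calc}(ii) and the mean value theorem, $\nabla f\prec A'$ then implies $f(x)-f(y)\prec dA'$. Consequently
\[
f(y)-f(x)\prec\min\{1,\lambda d\}A,\qquad B(x)-B(y)\prec Gd,\qquad v(x)-v(y)\prec Gd .
\]
In particular, the doubled derivatives of $(x-y)/d$ are $\prec1$. Lemma~\ref{calc}(iii) gives $\mathcal K(x-y)\prec d^{-3}$ and $\nabla\mathcal K(x-y)\prec d^{-4}$, uniformly in $d$. Integrating and summing over $d$ costs a factor $\log\lambda$, so $\mathsf Tf\prec A$. The commutator is the same integral with $\mathcal K(x-y)$ replaced by $(v(x)-v(y))\cdot\nabla\mathcal K(x-y)\prec Gd^{-3}$.
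\end{proof}

\subsection{Phases and profiles}\label{sec-prof}

Let $1/\ell$ be the least even integer $\ge\Gamma$. Consider the cubes $Q=x_Q+(-\ell,\ell)^3$ with $x_Q\in\ell\mathbb Z^3/\mathbb Z^3$. They fall into eight classes $c$ according to the parity of $x_Q/\ell$. The cubes of one class are disjoint, and $\Omega_c$ denotes their union. Rescaling a fixed Gevrey partition of unity gives functions $\psi_c$, compactly supported in $\Omega_c$, with $\sum_c\psi_c^2=1$. By \eqref{small}, \eqref{B1} and Lemma~\ref{calc}(iii), every Gevrey function rescaled to length $\ell$ is $\prec1$.

\begin{lemma}\label{phase}
Let $\xi$ be a unit vector orthogonal to $B(t_0,x_Q)$. There is a function $\phi$ on $Q$ such that $B(t_0)\cdot\nabla\phi=0$ and $\nabla\phi-\xi\prec\kappa$.
\end{lemma}
\begin{proof}
Work at time $t_0$. Let $\Phi_s$ be the flow of $\ell B$, and put $S=8c_0^3$. Let $\chi(x)=\chi_0(B(x_Q)\cdot(x-x_Q)/\ell)$, where $\chi_0$ is Gevrey, vanishes on $(-\infty,-1]$ and equals $1$ on $[1,\infty)$. At distance $\lesssim\ell$ from $x_Q$ we have $|B-B(x_Q)|\lesssim\kappa$. Since $|B(x_Q)|\ge c_0^{-1}$, it follows that $\chi\circ\Phi_S=1$ and $\chi\circ\Phi_{-S}=0$ on $Q$.

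Let $\tilde\psi$ be a Gevrey cutoff at scale $\ell$ which equals $1$ on $\Phi_s(Q)$ for $|s|\le S$. Put $f_+=\tilde\psi(1-\chi)\,\xi\cdot B$, $f_-=\tilde\psi\chi\,\xi\cdot B$ and
\[
\phi=\xi\cdot(x-x_Q)+\ell\int_0^S(f_+\circ\Phi_s-f_-\circ\Phi_{-s})\,ds .
\]
On $Q$ we find $B\cdot\nabla\phi=\xi\cdot B+f_+\circ\Phi_S-f_++f_-\circ\Phi_{-S}-f_-=0$.

By \eqref{B1}, $\xi\cdot B\prec\kappa$ on the support of $\tilde\psi$, so $\ell\nabla f_\pm\prec\kappa$. The gradient $u=\ell\nabla(f_\pm\circ\Phi_s)$ solves $(\partial_s-\ell B\cdot\nabla)u=\ell(\nabla B)^Tu$, and $[\ell B\cdot\nabla,X]$ has cost $\kappa$. Lemma~\ref{calc}(iv) gives $u\prec\kappa$.
\end{proof}

A \emph{background} is a frozen pair $(\bar v,\bar B)$ on $I$ which equals $(v,B)$ at $t_0$ and satisfies $\bar v-v\prec a$ and $\bar B-B\prec a$. For a background we put
\[
\bar D=\partial_t+\bar v\cdot\nabla,\qquad\DD Y=\partial_tY+[\bar v,Y],\qquad\DD^\flat P=\bar DP+(\nabla\bar v)^TP .
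\]
By \eqref{small}, $\nabla\bar v$ and $\nabla\bar B$ are $\prec\kappa/\tau$, the field $\bar B\cdot\nabla$ has cost $\kappa/\tau$, and Lemma~\ref{calc}(iv) applies to these three operators. The last two are Lie derivatives. They satisfy
\begin{equation}\label{lie}
\DD\curl P=\curl\DD^\flat P,\qquad\DD^\flat(Y\times Z)=\DD Y\times Z+Y\times\DD Z,\qquad\Div\DD Y=\bar D\Div Y .
\end{equation}

Fix a background, a class $c$ and a unit vector $e$. On each cube of the class choose a unit vector $\xi$ orthogonal to both $e$ and $B(t_0,x_Q)$, and take $\phi$ from Lemma~\ref{phase}. Transport $\Omega_c$, $\xi$ and $\phi$ by the flow of $\bar v$, and write $n=\nabla\phi$. Since $[\bar D,\bar B\cdot\nabla]=0$ and $\DD^\flat n=0$, on the moving set we have
\begin{equation}\label{eik}
\bar D\phi=0,\qquad\bar B\cdot n=0,\qquad n-\xi\prec\kappa .
\end{equation}

A \emph{profile} is a function $Y(t,x,\theta)$ supported in the image of $\operatorname{supp}\psi_c$ under this flow. Its mean in $\theta$ is $\langle Y\rangle$, and
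\[
Y^\sharp(t,x)=Y(t,x,\mu\phi(t,x)),\qquad\nabla_\mu=\nabla+\mu n\partial_\theta .
\]
Every substitution $\theta=\mu\phi+\mathrm{const}$ turns $\nabla_\mu$ into $\nabla$. By \eqref{eik}, it commutes with $\bar D$ and with $\bar B\cdot\nabla$. So the identities of vector calculus, including \eqref{lie}, hold for profiles when divergences, curls and brackets are formed with $\nabla_\mu$.

For a vector profile put $Y^*=(Y,\lambda^{-1}\mu\,n\cdot Y)$, and let $\nabla^*=(\nabla,\lambda\partial_\theta)$. Then $Y\cdot\nabla_\mu=Y^*\cdot\nabla^*$ and $\bar B^*=(\bar B,0)$. Since $\nabla n$ is symmetric, $[Y,Z]^*=Y^*\cdot\nabla^*Z^*-Z^*\cdot\nabla^*Y^*$. Hence, if $Y^*\prec A$ and $Z^*\prec A'$, then
\begin{equation}\label{br}
Y\cdot\nabla_\mu\text{ has cost }\lambda A,\qquad[Y,Z]^*\prec\lambda AA',\qquad[\bar B,Y]^*\prec\kappa A/\tau .
\end{equation}
The large parameter $\mu$ does not appear in these bounds. We call $Y$ a \emph{wave} if $\langle Y\rangle=0$ and $\nabla_\mu\cdot Y=0$. A wave satisfies $\mu\,n\cdot Y=-\partial_\theta^{-1}\Div Y$, so for waves $Y\prec A$ implies $Y^*\prec A$. This cancellation is familiar from nonlinear geometric optics \cite{Che06}.

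On profiles of zero mean define $\mathcal S=\mu^{-2}|n|^{-2}\partial_\theta^{-2}$, $\Delta_\mu=\nabla_\mu\cdot\nabla_\mu$ and
\[
E=1-\Delta_\mu\mathcal S=-\big(\Delta+2\mu\,n\cdot\nabla\partial_\theta+\mu(\Div n)\partial_\theta\big)\mathcal S,\qquad
\mathcal Q=\mathcal S\sum_{i=0}^{L-1}E^i,\qquad\Pi=-\curl_\mu\curl_\mu\mathcal Q .
\]
These operators are local in $x$, and $\Pi Y$ is a wave. We have
\begin{equation}\label{helm}
Y=\Delta_\mu\mathcal QY+E^LY=\Pi Y+\nabla_\mu(\nabla_\mu\cdot\mathcal QY)+E^LY .
\end{equation}
By \eqref{small} each factor $E$ gains $\kappa$. Using also \eqref{eik}, for $Y\prec A$ we get
\begin{equation}\label{helm2}
E^LY\prec\kappa^LA,\qquad\nabla_\mu\mathcal QY\prec A/\mu,\qquad\Pi Y=Y-(\xi\cdot Y)\xi+O(\kappa A).
\end{equation}

\subsection{Displacements}

As in \cite{EPP25,GS26}, we perturb a frozen pair by pushing it forward along a volume-preserving flow. Given a background and a divergence-free $\Xi$, solve for $s\in[0,1]$
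\begin{equation}\label{push}
\partial_sw_s+[\Xi,w_s]=\DD\Xi,\qquad\partial_sb_s+[\Xi,b_s]=[\bar B,\Xi],\qquad w_0=b_0=0,
\end{equation}
and put $(w,b)=(w_1,b_1)$. We use two cases. In the first, $\Xi$ is a wave. In the second, $\Xi$ is a curl independent of $\theta$, and the superscripts $*$ and $\sharp$ are to be ignored.

\begin{lemma}\label{disp}
Let $\Xi$ and $\DD\Xi$ be continuous and piecewise smooth in time. Then $(\bar v+w^\sharp,\bar B+b^\sharp)$ is a frozen pair, and
\begin{equation}\label{pot}
w=\DD\Xi+\curl_\mu\int_0^1\Xi\times w_s\,ds,\qquad b=[\bar B,\Xi]+\curl_\mu\int_0^1\Xi\times b_s\,ds .
\end{equation}
Suppose that $\Xi^*\prec\tau A$, $(\DD\Xi)^*\prec A$ and $(\DD^2\Xi)^*\prec A\omega/\tau$, where $A\le a$ and $\omega(t)\ge1$. Then
\[
(w_s-s\DD\Xi)^*\prec\kappa A,\qquad b_s^*\prec\kappa A,\qquad\DD w_s-s\DD^2\Xi\prec\kappa A\omega/\tau .
\]
\end{lemma}
\begin{proof}
By \eqref{push}, the space-time fields $\partial_t+\bar v+w_s^\sharp$ and $\bar B+b_s^\sharp$ are the push-forwards of $\partial_t+\bar v$ and $\bar B$ by the flow of $\Xi^\sharp$. So they commute and are divergence-free. Integrating \eqref{push} gives \eqref{pot}. The field $\Xi^\sharp$ has zero spatial mean, since it is a curl or is divergence-free with compact support in disjoint topological balls. Hence $w^\sharp$ has zero mean.

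The field $\Xi\cdot\nabla_\mu$ has cost $\lambda\tau A\le\kappa$, and $\nabla^*\Xi^*\prec\kappa$. Lemma~\ref{calc}(iv) and \eqref{br} give $w_s^*\prec A$ and $b_s^*\prec\kappa A$. By the Jacobi identity,
\[
\partial_s\DD w_s+[\Xi,\DD w_s]=\DD^2\Xi-[\DD\Xi,w_s],\qquad[\DD\Xi,w_s]^*\prec\lambda A^2\le\kappa A/\tau .
\]
Thus $(\DD w_s)^*\prec A\omega/\tau$. Now integrate the equations for $w_s$ and $\DD w_s$ in $s$, and bound the brackets by \eqref{br}.
\end{proof}

For divergence-free perturbations the defect changes by
\begin{equation}\label{dF}
\begin{gathered}
F(\bar v+w,\bar B+b)-F(\bar v,\bar B)=\PP\big(\mathcal L(w,b)+w\cdot\nabla w-b\cdot\nabla b\big),\\
\mathcal L(w,b)=\DD w+2w\cdot\nabla\bar v-[\bar B,b]-2b\cdot\nabla\bar B .
\end{gathered}
\end{equation}
We have $\curl P\cdot\nabla f=\Div(P\times\nabla f)$ and $[\bar B,\curl P]=\curl(\bar B\cdot\nabla P+(\nabla\bar B)^TP)$. Also, $\curl P$ is the divergence of a matrix with entries $0,\pm P_i$. So for $P,P'\prec a^2\tau$ independent of $\theta$,
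\begin{equation}\label{Lcurl}
\mathcal L(\curl P,\curl P')=\curl\DD^\flat P+\Div O(\kappa a^2).
\end{equation}

\subsection{Intermittent functions in time}

Divide $I$ into $144$ equal \emph{slots}. Each slot $J$ contains three \emph{pulse intervals} of length $\tau'$: one at its left end, one centred at its midpoint and one at its right end. Let $g_1,g_2,g_3$ be their indicator functions divided by $\tau'$. Let $\mathcal P$ be the union of all $432$ pulse intervals, and set
\[
\omega=1+\frac\tau{\tau'}\mathbf 1_{\mathcal P},\qquad\text{so that}\qquad\int_I\omega\,dt\lesssim\tau,\qquad\omega\le\omega/\tau\le2\Lambda .
\]
Define $\zeta_J$ by $\zeta_J''=g_1-2g_2+g_3$, with $\zeta_J=\zeta_J'=0$ at the left end of $J$. Then $\zeta_J$ is supported in $J$ and is even about its midpoint. Moreover
\[
|\zeta_J|\le\tau,\qquad|\zeta_J'|\le1,\qquad|\zeta_J''|\le2\omega/\tau,\qquad\tau_*:=\int(\zeta_J')^2\,dt\sim\tau .
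\]

The following is a second order version of the temporal corrector of \cite{CL21,WZ23}. It balances a source spread over an interval by two pulses.

\begin{lemma}\label{two}
Let $J$ be a slot or $I$ itself, and let $g_1,g_3$ be the pulses at its two ends. Let $\mathsf D$ be $\DD$ or $\DD^\flat$, and let $h\prec A\omega/\tau$ on $J$. There are fields $y,k_1,k_3$, depending linearly on $h$, such that $y=\mathsf Dy=0$ at both ends of $J$ and
\[
\mathsf D^2y=h+g_1k_1+g_3k_3,\qquad y\prec\tau A,\qquad\mathsf Dy,\ k_1,\ k_3\prec A .
\]
If $\mathsf D=\DD$ and $h$ is a wave, then $y,k_1,k_3$ are waves. Let $y_0$ solve $\mathsf D^2y_0=h$ with zero data at the left end. If $y_0/\tau$ and $\mathsf Dy_0$ are $\prec A'$ at the right end, then $k_1,k_3\prec A'$.
\end{lemma}
\begin{proof}
Lemma~\ref{calc}(iv) gives $\mathsf Dy_0\prec A$ and $y_0\prec\tau A$. Define $k_1,k_3$ by $\mathsf Dk_i=0$ and by the conditions
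\[
k_1+k_3=-\mathsf Dy_0,\qquad(|J|-\tau'/2)k_1+(\tau'/2)k_3=-y_0
\]
at the right end. Let $\zeta_i''=g_i$ with zero data at the left end, and take $y=y_0+\zeta_1k_1+\zeta_3k_3$. The bounds follow from Lemma~\ref{calc}(iv). The statement on waves follows from \eqref{lie} and the fact that $\DD$ commutes with $\langle\cdot\rangle$.
\end{proof}

\section{Proof of Proposition~\ref{main}}

The perturbation consists of a slow displacement, which acts as a temporal corrector, and of one fast wave in each slot. Such a splitting is used in the Lagrangian mean theory \cite{AM78}. Different directions occupy disjoint times, as in \cite{GR24}. Each wave is started, reversed and stopped by three pulses. Between the pulses it solves the equations up to a negligible error, and this is what concentrates the new defect in time.

\subsection{Constructing perturbations}

The construction depends on a symmetric matrix field $\Sigma(t,x)\prec\lambda^{-\eta}a^2\omega$, piecewise smooth in time, which is chosen in Section~\ref{sec-def}. All estimates in the present subsection also hold for families $\Sigma$ depending on a parameter.

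Let $e_1,\dots,e_9$ be the three coordinate vectors together with the normalized sums and differences of pairs of them. Then $\sum_je_j\otimes e_j=3\,\mathrm{Id}$, and there are linear forms $l_j$ such that $M=\sum_jl_j(M)e_j\otimes e_j$ for every symmetric $M$.

Let $\bar t$ be the midpoint of $I$. Label the $144$ slots by triples $(c,j,\pm)$, in such a way that the slots $(c,j,\pm)$ have midpoints $\bar t\pm t_{cj}$ with $t_{cj}\ge\tau/288$. Extend $\psi_c$ from time $t_0$ by $D\psi_c=0$. For $i=0,1$, let $\Sigma_i(t,x)$ be the time integral over $I$ of $(t'-\bar t)^i\Sigma(t',\cdot)$ along the trajectory of $v$ through $(t,x)$. Then $D\Sigma_i=0$. Lemma~\ref{calc}(iv), used forward and then backward, gives $\Sigma_i\prec\lambda^{-\eta}a^2\tau^{i+1}$.

For the slot $J=(c,j,\pm)$ put $e_J=e_j$ and
\[
\rho_J=a\psi_c\Big(1+\frac{l_j(\Sigma_0\pm\Sigma_1/t_{cj})}{2\tau_*a^2}\Big)^{1/2}.
\]
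Then $\rho_J\prec a$ and $D\rho_J=0$. Finally define
\begin{equation}\label{S}
S=\Sigma-\sum_J(\zeta_J')^2\rho_J^2\,e_J\otimes e_J+\frac{6a^2\tau_*}\tau\,\mathrm{Id}\prec a^2\omega .
\end{equation}
Along a trajectory of $v$, the sum in \eqref{S} has integral $6a^2\tau_*\mathrm{Id}+\Sigma_0$, and its product with $t-\bar t$ has integral $\Sigma_1$. So $S$ and $(t-\bar t)S$ have zero integral along every trajectory.

\begin{lemma}[Temporal corrector]\label{slow}
There is a background $(\bar v,\bar B)$, equal to $(v,B)$ at both ends of $I$, such that $\bar v-v\prec\kappa a$, $\bar B-B\prec\kappa a$ and
\[
F(\bar v,\bar B)=F(v,B)+\PP\Div(S+M),\qquad M\prec\kappa a^2\omega .
\]
\end{lemma}
\begin{proof}
In this proof $\DD$, $\DD^\flat$ and $\mathcal L$ refer to $(v,B)$. Solve $DS_1=S$, $DS_2=S_1$ and $(\DD^\flat)^2P_0=\mathcal TS$, with zero data at $t_0$. Then $S_i\prec a^2\tau^i$. The two vanishing moments of $S$ give $S_1(t_1)=S_2(t_1)=0$. By Lemma~\ref{CZ},
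\[
\DD^\flat(\DD^\flat P_0-\mathcal TS_1)=-[D,\mathcal T]S_1-(\nabla v)^T\mathcal TS_1\prec\kappa a^2 .
\]
Hence $\DD^\flat P_0-\mathcal TS_1\prec\kappa a^2\tau$, and in the same way $P_0-\mathcal TS_2\prec\kappa a^2\tau^2$. At time $t_1$ both $P_0/\tau$ and $\DD^\flat P_0$ are therefore $\prec\kappa a^2\tau$. Lemma~\ref{two} yields $P$, with $P=\DD^\flat P=0$ at both ends, such that
\[
P\prec a^2\tau^2,\qquad\DD^\flat P\prec a^2\tau,\qquad(\DD^\flat)^2P=\mathcal TS+O(\kappa a^2\omega).
\]

Apply Lemma~\ref{disp} to $\Xi=\curl P$, with $A=\lambda a^2\tau\le\kappa a$, and put $(\bar v,\bar B)=(v+w,B+b)$. Then $w,b\prec\kappa a$. By \eqref{pot}, $w=\curl P_w$ and $b=\curl P_b$, where
\[
P_w=\DD^\flat P+\int_0^1\Xi\times w_s\,ds,\qquad P_b=B\cdot\nabla P+(\nabla B)^TP+\int_0^1\Xi\times b_s\,ds .
\]
Both are $\prec a^2\tau$. By \eqref{lie} and Lemma~\ref{disp}, $\DD^\flat P_w=\mathcal TS+O(\kappa a^2\omega)$. Also $w\otimes w-b\otimes b\prec\kappa^2a^2$. The claim follows from \eqref{dF}, \eqref{Lcurl} and $\curl\mathcal TS=\PP\Div S$.
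\end{proof}

From now on the background is the one given by Lemma~\ref{slow}. On the slot $J=(c,j,\pm)$ we use the phase of Section~\ref{sec-prof} for the class $c$ and the vector $e=e_J$.

\begin{lemma}[Wave on one slot]\label{fast}
There are profiles $w,b$ on $J$, vanishing at its ends, such that $(\bar v+w^\sharp,\bar B+b^\sharp)$ is a frozen pair, $w^*\prec a$, $b^*\prec\kappa a$, and $\|w^\sharp\|_{H^{-1}}\le(\log\lambda)^C\kappa a$. Moreover
\[
F(\bar v+w^\sharp,\bar B+b^\sharp)=F(\bar v,\bar B)+\PP\Div\big((\zeta_J')^2\rho_J^2\,e_J\otimes e_J+M_J+R_J^\sharp\big)+\PP f_J^\sharp .
\]
Here $M_J\prec\kappa a^2\omega$ is independent of $\theta$, the profile $R_J\prec a/(\mu\tau')$ vanishes for $t\notin\mathcal P$, and the profile $f_J$ is negligible.
\end{lemma}
\begin{proof}
We drop the index $J$ on $\zeta,\rho,e$. Let $V_0=\sqrt2\,\rho\,e\cos2\pi\theta$, and let $V$ be the wave with $\DD V=0$ and $V(t_0)=\Pi V_0(t_0)$. Then $V\prec a$. Since $\xi\cdot e=0$, \eqref{helm2} gives $V-V_0\prec\kappa a$ at $t_0$. Also
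\[
\bar D(V-V_0)=V\cdot\nabla\bar v-(\bar v-v)\cdot\nabla V_0\prec\kappa a/\tau .
\]
Thus $V=V_0+O(\kappa a)$ on $I$, and $\langle V\otimes V\rangle=\rho^2e\otimes e+O(\kappa a^2)$.

\emph{The oscillating part.} For a wave $h\prec a\omega/\tau$ on $J$, take $y,k_1,k_3$ from Lemma~\ref{two} and put $\Xi=\zeta V+y$. This wave and $\DD\Xi$ vanish at the ends of $J$, and
\[
\DD^2\Xi=h+k,\qquad k=\zeta''V+g_1k_1+g_3k_3\prec a/\tau' .
\]
The wave $k$ vanishes for $t\notin\mathcal P$. Let $w,b$ be given by Lemma~\ref{disp} with $A=a$. By \eqref{dF}, the defect changes by $\PP\mathcal F^\sharp$, where
\[
\mathcal F=\mathcal L(w,b)+w\cdot\nabla_\mu w-b\cdot\nabla_\mu b .
\]
Lemma~\ref{disp}, \eqref{br} and \eqref{small} give $\mathcal F-\DD^2\Xi\prec\kappa a\omega/\tau$. The map
\[
\mathcal N(h)=\Pi\big(\mathcal F-\langle\mathcal F\rangle-\DD^2\Xi\big)
\]
therefore sends waves $\prec a\omega/\tau$ to waves $\prec\kappa a\omega/\tau$, also in the presence of an additional parameter. By Lemma~\ref{iter}, we may fix $h\prec\kappa a\omega/\tau$ with $h+\mathcal N(h)\prec\kappa^La\omega/\tau$, which is negligible.

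Apply the second identity in \eqref{helm} to $\mathcal F-\langle\mathcal F\rangle-\DD^2\Xi$, and the first one to $k$. This gives
\[
\mathcal F=\langle\mathcal F\rangle+\nabla_\mu\cdot R_J+\nabla_\mu\pi_J+f_J,\qquad R_J=\nabla_\mu\mathcal Qk,
\]
for a scalar profile $\pi_J$. By \eqref{helm2}, $R_J$ and $f_J$ have the stated bounds. The term $\nabla\pi_J^\sharp$ is annihilated by $\PP$.

\emph{The mean part.} Since $h\prec\kappa a\omega/\tau$, Lemmas~\ref{two} and \ref{disp} give
\begin{equation}\label{lead}
\begin{gathered}
\Xi=\zeta V+O(\kappa a\tau),\qquad\DD\Xi=\zeta'V+O(\kappa a),\\
w_s=s\zeta'V+O(\kappa a),\qquad\DD w_s=s\zeta''V+O(\kappa a\omega/\tau).
\end{gathered}
\end{equation}
We have $\langle\mathcal F\rangle=\mathcal L(\langle w\rangle,\langle b\rangle)+\Div\langle w\otimes w-b\otimes b\rangle$, and by \eqref{lead}
\[
\langle w\otimes w-b\otimes b\rangle=(\zeta')^2\rho^2e\otimes e+O(\kappa a^2).
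\]
By \eqref{pot}, $\langle w\rangle$ and $\langle b\rangle$ are the curls of $P=\int_0^1\langle\Xi\times w_s\rangle\,ds$ and $P'=\int_0^1\langle\Xi\times b_s\rangle\,ds$. Both are $\prec a^2\tau$. Since $V\times V=0$, \eqref{lie} and \eqref{lead} give
\[
\DD^\flat P=\int_0^1\langle\DD\Xi\times w_s+\Xi\times\DD w_s\rangle\,ds\prec\kappa a^2\omega .
\]
By \eqref{Lcurl}, $\mathcal L(\langle w\rangle,\langle b\rangle)=\Div O(\kappa a^2\omega)$. This produces $M_J$.

Finally, \eqref{helm}, \eqref{helm2} and \eqref{lead} give $w=\nabla_\mu\cdot O(a/\mu)+O(\kappa a)$, which proves the $H^{-1}$ bound.
\end{proof}

Let $(\tilde v,\tilde B)$ be the frozen pair on $I$ which equals $(\bar v+w^\sharp,\bar B+b^\sharp)$ on each slot.

\subsection{Constructing the defect field}\label{sec-def}

By hypothesis and Lemma~\ref{CZ}, $R_0=\mathcal RF(v,B)$ is symmetric and $R_0\prec\lambda^{-\eta}a^2$. Add the identities of Lemmas~\ref{slow} and \ref{fast}. The stresses $(\zeta_J')^2\rho_J^2e_J\otimes e_J$ cancel by \eqref{S}. On the slot $J$ we are left with
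\[
F(\tilde v,\tilde B)=\PP\Div\big(R_0+\Sigma+\mathcal M(\Sigma)+R_J^\sharp\big)+\PP f_J^\sharp,\qquad\mathcal M(\Sigma)=\mathcal R\Div(M+M_J).
\]
The map $\mathcal M$ sends symmetric fields $\prec\lambda^{-\eta}a^2\omega$ to symmetric fields $\prec\kappa a^2\omega$, also for families. Apply Lemma~\ref{iter} with $\varepsilon=\lambda^{-\eta}$. It gives a choice of $\Sigma$ for which
\[
\Div\big(R_0+\Sigma+\mathcal M(\Sigma)\big)\prec\lambda\cdot\lambda^{-\eta L}a^2\omega,
\]
and this is negligible. We fix this $\Sigma$. Then
\begin{equation}\label{newF}
F(\tilde v,\tilde B)=\PP(\Div R_J^\sharp+\tilde f^\sharp)\quad\text{on }J,
\end{equation}
where $\tilde f$ is the sum of a negligible profile and a negligible field independent of $\theta$.

\subsection{Estimates on the perturbations}

\begin{lemma}\label{est}
The pair $(\tilde v,\tilde B)$ satisfies \eqref{inc1} and \eqref{inc2} with the right-hand sides halved. It has size $(\Lambda,G',\lambda^\eta a/(\mu\tau'))$ on $I$. For $t\notin\mathcal P$ its defect is $\PP f$ with $|f|_{\X',1}\le\delta_*$, where $\X'=\X(\tilde B;\Lambda,G')$.
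\end{lemma}
\begin{proof}
The first assertion follows from Lemmas~\ref{slow} and \ref{fast}, since $\mu\le\Lambda$.

Let $H\prec A$ be the sum of a profile and a function independent of $\theta$. Then
\[
\nabla H^\sharp=(\nabla_\mu H)^\sharp,\qquad\tilde B\cdot\nabla H^\sharp=(\bar B\cdot\nabla H+b\cdot\nabla_\mu H)^\sharp .
\]
The operator on the right has cost $\mu$ in the first formula. In the second it has cost $\Gamma+a\lambda$, by \eqref{br}. From \eqref{par}, $\Lambda\ge\lambda^\eta\mu$ and $\Lambda^{2\eta}G'\ge\lambda^\eta\max\{\Gamma,a\lambda\}$. So each element of $\X'$ acts on $H$ as $\lambda^{-\eta}$ times a vector field of cost $1$. Lemma~\ref{calc}(ii) gives
\begin{equation}\label{close}
|H^\sharp|_{\X',1}\le A\sum_{k\ge0}\lambda^{-\eta k}(\log\lambda)^{C(k+1)}\le\lambda^{\eta/2}A .
\end{equation}
Apply this to $\nabla\bar v+\nabla_\mu w$ and $\nabla\bar B+\nabla_\mu b$, which are $\prec G+a\mu$, and to $R_J$ and $\tilde f$ in \eqref{newF}.
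\end{proof}

The gain $\lambda^{-\eta k}$ in \eqref{close} restores the Gevrey radius. For this reason no mollification is needed, and the induction equation is never disturbed.

\subsection{Concentrating the remaining defect}

It remains to deal with the negligible defect outside $\mathcal P$. We adapt the gluing of exact solutions from \cite{Ise18,BCV22} so that it preserves the induction equation. We use the classical local theory \cite{Sch88}: smooth data for \eqref{MHD} have a smooth solution, which continues as long as its $H^3$ norm stays bounded.

In this subsection $\prec$ refers to the family $\{\Lambda^{-1}\partial_1,\Lambda^{-1}\partial_2,\Lambda^{-1}\partial_3\}$, and $\DD,\mathcal L$ refer to $(\tilde v,\tilde B)$. By Lemma~\ref{est}, the fields $\tilde v,\tilde B$ and their gradients have norm $\lesssim\Lambda$ at radius $1$ for this family.

Each component of $I\setminus\mathcal P$ has length at least $\tau/300$. Cut these components into intervals of length between $\Lambda^{-6}$ and $2\Lambda^{-6}$. There are at most $\Lambda^6$ of them.

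\begin{lemma}\label{glue}
On each such interval $[s_0,s_1]$ there is a frozen pair $(v^1,B^1)$, equal to $(\tilde v,\tilde B)$ at both ends, with $(v^1-\tilde v,B^1-\tilde B)\prec\Lambda^{-2N}$. Its defect vanishes on $[s_0,s_1-\tau'']$, and it has size $(\Lambda^3,\Lambda^3,\Lambda^{-N})$.
\end{lemma}
\begin{proof}
\emph{The exact solution.} Let $(\tilde v+\hat w,\tilde B+\hat b)$ be the smooth solution of \eqref{MHD} with $\hat w(s_0)=\hat b(s_0)=0$. The fields $z^\pm=\tilde v\pm\tilde B$ and $y^\pm=\hat w\pm\hat b$ satisfy
\begin{equation}\label{els}
\partial_ty^\pm+\PP\big((z^\mp+y^\mp)\cdot\nabla y^\pm+y^\mp\cdot\nabla z^\pm\big)=-F(\tilde v,\tilde B).
\end{equation}
Put $\|f\|_r=\sum_kr^kk!^{-2}\Lambda^{-k}\max_{|\alpha|=k}\|\partial^\alpha f\|_{H^3}$. By Lemma~\ref{est},
\[
\|z^\pm\|_{1/2}+\|\nabla z^\pm\|_{1/2}\lesssim\Lambda^4,\qquad\|F(\tilde v,\tilde B)\|_{1/2}\lesssim\Lambda^3\delta_* .
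\]
Apply $\partial^\alpha$, with $|\alpha|=k$, to \eqref{els}, and use the usual $H^3$ energy estimate for the term in which all $k$ derivatives fall on $\nabla y^\pm$. For the other terms use that $H^3$ is an algebra. The terms with $j\ge1$ derivatives on $z^\mp+y^\mp$ have $k-j+1$ derivatives on $y^\pm$, and they enter with the weight
\[
\binom kj\frac{j!^2(k-j+1)!^2}{k!^2}\le k-j+1 .
\]
Let $Y(t,r)$ be a partial sum of $\|y^+\|_r+\|y^-\|_r$. For $r\le1/2$, and as long as $Y\le1$, we obtain
\[
\partial_tY\le C\Lambda^5(\partial_rY+Y+\delta_*).
\]
Along $r=1/2-C\Lambda^5(t-s_0)\ge1/4$, Gronwall's inequality gives $Y\le\delta_*$. So the solution exists on $[s_0,s_1]$. By Sobolev embedding and \eqref{els}, it satisfies $\hat w,\hat b\prec\delta_*$ and $\DD\hat w\prec\Lambda^5\delta_*$.

\emph{Undoing the displacement.} Let $\mathcal U_{t,s}$ be the push-forward by the flow of $\tilde v$ from time $s$ to time $t$. It is the solution operator of $\DD Y=0$. It preserves brackets, divergence-free fields and their means, and it maps $\tilde B(s)$ to $\tilde B(t)$. By Lemma~\ref{calc}(iv) it preserves bounds of the form $\prec A$. Let
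\[
\varsigma(t)=s_0+(t-s_0)\Big(1-\frac{(t-s_1+\tau'')_+^2}{(\tau'')^2}\Big).
\]
This is a $C^1$ map of $[s_0,s_1]$ into itself. It equals $t$ for $t\le s_1-\tau''$, and $\varsigma(s_1)=s_0$. Moreover $|\varsigma'|\lesssim\Lambda^N$ and $|\varsigma''|\lesssim\Lambda^{2N}$. Define
\[
w(t)=\varsigma'(t)\,\mathcal U_{t,\varsigma(t)}\hat w(\varsigma(t)),\qquad b(t)=\mathcal U_{t,\varsigma(t)}\hat b(\varsigma(t)),\qquad(v^1,B^1)=(\tilde v+w,\tilde B+b).
\]
The pair $(w,b)$ vanishes at both ends, and equals $(\hat w,\hat b)$ for $t\le s_1-\tau''$. The induction equation of the exact solution reads $\DD\hat b=-[\hat w,\tilde B+\hat b]$. Therefore
\[
\DD b=\varsigma'\,\mathcal U_{t,\varsigma}(\DD\hat b)(\varsigma)=-[w,\tilde B+b],
\]
which shows that $(v^1,B^1)$ is a frozen pair. We also have $w,b\prec\Lambda^N\delta_*$ and
\[
\DD w=\varsigma''\,\mathcal U_{t,\varsigma}\hat w(\varsigma)+(\varsigma')^2\,\mathcal U_{t,\varsigma}(\DD\hat w)(\varsigma)\prec\Lambda^{2N+5}\delta_*=\Lambda^{-N-1}.
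\]
By \eqref{dF}, the new defect is $\PP f$ with $f\prec\Lambda^{-N-1}$. Finally $B^1,\nabla v^1,\nabla B^1\prec\Lambda$. So each element of $\X(B^1;\Lambda^3,\Lambda^3)$ is $\Lambda^{-1}$ times a vector field of cost $1$, and the asserted size follows as in \eqref{close}.
\end{proof}

\subsection{Conclusion}

\noindent\textbf{Proof of Proposition~\ref{main}.} Let $(v^1,B^1)$ equal $(\tilde v,\tilde B)$ on $\mathcal P$, and define it by Lemma~\ref{glue} on the rest of $I$. The pieces agree at their common endpoints, so this is a frozen pair. It equals $(v,B)$ at both ends of $I$. Lemmas~\ref{est} and \ref{glue} give \eqref{inc1} and \eqref{inc2}, since $a\ge\lambda^{-1}$. The intervals of type (i) are the $432$ pulse intervals, with the size given by Lemma~\ref{est}. The intervals of type (ii) are the intervals $[s_1-\tau'',s_1]$ of Lemma~\ref{glue}. The defect vanishes at all other times. \qed

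\end{document}
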